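\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{teo}[defin]{Theorem}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{lema}[defin]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[defin]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title[Reduction of Singularities in O-minimal Structures]{Reduction of Singularities in Polynomially Bounded O-minimal Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a global reduction of singularities, in class $C^r$ for any finite $r$, for the sets and functions definable in an arbitrary polynomially bounded o-minimal expansion of the real field. A finite sequence of weighted real blowing-ups, with closed nonsingular centers lying over a prescribed singular set, turns given functions into monomials times units and makes a given submanifold transversal to the boundary. No power series expansion or quasianalyticity is assumed, and polynomial boundedness is necessary.
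\end{abstract}

\maketitle

\section{Introduction}

An o-minimal expansion $\mathcal R$ of the real field is \emph{polynomially bounded} if every definable function of one variable grows at infinity at most like a power. The numbers $\lambda$ for which $x^\lambda$ is definable form its \emph{field of exponents} $K$. The semialgebraic and the globally subanalytic sets are the classical examples. Others are generated by convergent generalized power series \cite{DS1}, by quasianalytic Denjoy--Carleman classes \cite{RSW}, or by Dulac maps of non-resonant saddles \cite{KRS}. In these last cases, o-minimality is deduced from a local reduction of singularities of the generating functions. Here we go in the opposite direction, and deduce a global reduction of singularities from o-minimality and polynomial boundedness alone.

\medskip

Global reduction by blowing-ups with closed centers is due to Hironaka \cite{Hi} for algebraic and analytic functions, and to Bierstone and Milman \cite{BM} for Denjoy--Carleman classes. With real exponents, there are two basic local results. Mart\'in Villaverde, Rolin and Sanz S\'anchez \cite{MRS} monomialize generalized analytic functions by finitely many sequences of local blowing-ups. Rolin and Servi \cite{RS} prove a local rectilinearization theorem in the structures generated by generalized quasianalytic algebras. Molina-Samper, Palma-M\'arquez and Sanz S\'anchez raise the problem of using a single sequence with closed centers, and obtain the following first step.

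\medskip

{\bf Stratified Reduction Theorem \cite{MPS}.} After finitely many blowing-ups of closures of boundary strata, a nonzero germ of generalized analytic function is locally a monomial in the boundary coordinates times a function which does not vanish identically on the stratum.

\medskip

The second factor can still have arbitrary singularities. Moreover, all these results work with series, which a general structure does not provide. For instance, the structure of Le Gal and Rolin \cite{LR} is polynomially bounded and has no $C^\infty$ cell decomposition, so it lies outside the scope of \cite{RS} (see \cite{Gu} for an extension of that framework). In a general structure one has two substitutes. The preparation theorem of van den Dries and Speissegger \cite{DS2} describes a function piecewise, with respect to one variable. Paw\l ucki's strict $C^r$ triangulations \cite{Pa} make continuous definable functions differentiable, in any o-minimal structure. Neither gives a sequence of blowing-ups, and neither preserves the open set where the data are already regular.

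There are two obstacles to a theorem of Hironaka's type. First, there is no multiplicity which could decrease, and there are no coherent ideals to define centers. Secondly, an induction by projections produces discontinuous data, whose discriminants meet the regular locus and so must not be blown up.

\medskip

We work with \emph{generalized manifolds of class $r$}, defined in Section \ref{sec:prelim}. They are modelled on $\R_+^k\times\R^l$, where $\R_+=[0,\infty)$. Their functions, called \emph{of class $\G^r$}, are the definable ones whose derivatives of order at most $r$ with respect to $x_i\partial/\partial x_i$ and $\partial/\partial y_j$ are continuous up to the boundary. The boundary components are assumed to have global equations. Spheres, cubes and all compact Nash manifolds are examples, and they are \emph{smooth}, that is, of class $r$ for every $r$. Blowing-ups are real oriented ones, with weights in $K$. Our main result is the following.

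\begin{teo}[Reduction of Singularities]\label{th:main}
Let $\mathcal R$ be a polynomially bounded o-minimal expansion of the real field and let $r\ge1$. Let $M$ be a compact smooth generalized manifold, and let $Z\subset M$ be a closed, nowhere dense definable set containing $\partial M$. Consider positive definable $C^r$ functions $f_1,\dots,f_m$ on $M\setminus Z$ and a closed definable $C^{r+2}$ submanifold $X$ of $M\setminus Z$, possibly empty. Then there is a finite sequence of blowing-ups of class $r$
$$
\pi:M'=M_\ell\to M_{\ell-1}\to\cdots\to M_0=M,
$$
with closed nonsingular centers lying over $Z$, such that:
\begin{enumerate}
\item[a)] $\pi^{-1}(Z)=\partial M'$, and $\pi$ induces a $C^r$ diffeomorphism $M'\setminus\partial M'\to M\setminus Z$.
\item[b)] In a chart $(x,y)$ centered at any point of $M'$, we have $f_i\circ\pi=x^{\alpha_i}u_i$, where $\alpha_i$ has entries in $K$ and $u_i$ is positive of class $\G^r$.
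\item[c)] The closure of $\pi^{-1}(X)$ is given near each of its points, in a suitable chart, by $y_1=\dots=y_c=0$.
\end{enumerate}
\end{teo}

The theorem applies to any definable function $f$ on $M$, continuous or not. Indeed, outside a suitable $Z$ the function is $C^r$, and on each connected component it is either identically zero or nowhere zero. Thus $f\circ\pi$ is locally $0$ or $\pm x^\alpha u$ on the interior. Functions and sets in $\R^n$ are covered by taking for $M$ the sphere and adding the point at infinity to $Z$. We also get a statement involving only ordinary manifolds.

\begin{teo}[Normal Crossings Compactification]\label{th:comp}
Let $\mathcal R$ and $r$ be as above. Let $U\subset\R^N$ be a definable $C^{r+2}$ submanifold and let $f_1,\dots,f_m$ be positive definable $C^r$ functions on $U$. Then $U$ is the interior of a compact definable $C^r$ manifold with corners $U'$ on which each $f_i$ is locally a monomial in the boundary coordinates, with exponents in $K$, times a positive $C^r$ function. If $U$ is bounded, the inclusion extends to a $C^r$ map from $U'$ onto the closure of $U$.
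\end{teo}

Polynomial boundedness is necessary for both theorems. Without it, $e^{-1/x}$ is definable \cite{Mi}, and the functions $x$ and $e^{-1/x}$ on $(0,1)$ cannot be made monomial simultaneously. The finiteness of $r$ is also unavoidable for arbitrary definable functions, by \cite{LR}.

For generalized analytic functions, Theorem \ref{th:main} solves the problem of \cite{MPS} in every dimension and in every finite class of differentiability. It is global on compact manifolds whose boundary components have global equations. We do not claim that the centers are generalized analytic. The sequence depends on $r$ and is not canonical.

\medskip

The proof is an induction by projections, in the tradition of Jung. Its main point is to replace all the piecewise data by finitely many functions that are differentiable on the \emph{whole} interior of the base, so that nothing is ever blown up there. This is possible because the estimates we need are open conditions and survive the addition of superfluous data. The induction is done on orthants only, where a global projection exists. It is then carried to other manifolds by generic translations.

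In Section \ref{sec:prelim} we introduce the manifolds and their blowing-ups. Section \ref{sec:strat} contains two principalization lemmas, and shows that a function with bounded logarithmic derivatives becomes monomial after combinatorial blowing-ups. Section \ref{sec:orthant} treats orthants. In Section \ref{sec:global} we pass to compact manifolds and to submanifolds, and we prove the two theorems.

\section{Preliminaries}\label{sec:prelim}

\subsection{O-minimal Tools}
We fix $\mathcal R$ and $K$ as above. Definable means definable with parameters. We use freely cell decomposition, monotonicity, definable choice, and the definable versions of Tietze's theorem, of $C^q$ cut-off functions, of tubular neighborhoods and of Sard's theorem \cite{D2,DM}. We also need the following results.

\medskip

{\bf Growth \cite{Mi,DM}.} A positive definable germ at $0^+$ is asymptotic to $cx^\lambda$ with $c>0$ and $\lambda\in K$. Let $h$ be continuous and definable on a compact set $A$. A continuous definable function on $A$ vanishing on $h^{-1}(0)$ is $O(|h|^\varepsilon)$ for some $\varepsilon>0$. A continuous definable function on $A\setminus h^{-1}(0)$ is $O(|h|^{-N})$ for some $N$. We refer to the last two facts as \L ojasiewicz's inequality.

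\smallskip

{\bf Approximation \cite{Es}.} Let $0\le r\le q<\infty$. Let $f$ and $\varepsilon>0$ be definable functions on an open subset of $\R^n$, of classes $C^r$ and $C^0$. There is a definable $C^q$ function $g$ with $|\partial^\alpha(f-g)|<\varepsilon$ for $|\alpha|\le r$.

\smallskip

{\bf Wilkie's inequality \cite[Section 5]{D1}.} Let $\mathcal R_0\preceq\mathcal R_1$ be elementary extensions of $\mathcal R$, with $\mathcal R_1$ generated over $\mathcal R_0$ by $d$ elements under definable functions. The value group of the convex hull of $\mathcal R_0$ in $\mathcal R_1$ is a $K$-vector space of dimension at most $d$.

\medskip

The next lemma is a uniform variant of the polyhedrality of logarithmic limit sets \cite{Al}.

\begin{lema}\label{lem:walls}
Let $(A_t)_{t\in\R^m}$ be a definable family of subsets of $\R_{>0}^k$ of dimension less than $k$. There is a finite set $\Lambda\subset K^k\setminus\{0\}$ with the following property. For each $t$ there is $C>0$ such that every $x\in A_t$ satisfies $1/C\le x^\lambda\le C$ for some $\lambda\in\Lambda$.
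\end{lema}
\begin{proof}
Suppose not. Consider the conditions $x\in A_t$ and $x^\lambda\notin[1/C(t),C(t)]$, for all $\lambda\in K^k\setminus\{0\}$ and all positive definable functions $C$. They are finitely satisfiable, so some $(t,x)$ in an elementary extension satisfies them all. Let $\mathcal R_0=\mathcal R\langle t\rangle$ and $\mathcal R_1=\mathcal R_0\langle x\rangle$. The values of $x_1,\dots,x_k$ with respect to the convex hull of $\mathcal R_0$ are independent over $K$. But $\mathcal R_1$ is generated over $\mathcal R_0$ by fewer than $k$ elements, since $\dim A_t<k$. This contradicts Wilkie's inequality.
\end{proof}

\subsection{Generalized Manifolds of Finite Class}
The following category is a definable, finite order analogue of those in \cite{MRS} and \cite{Jo}, and its differential calculus is Melrose's \cite{Me}.

On $\R_+^k\times\R^l$ we call $x_1,\dots,x_k$ the \emph{boundary coordinates} and $y_1,\dots,y_l$ the \emph{free coordinates}. For an open subset $V$, put $V^\circ=V\cap\{x_1\cdots x_k>0\}$. The \emph{logarithmic derivations} $D_1,\dots,D_{k+l}$ are the $x_i\partial/\partial x_i$ followed by the $\partial/\partial y_j$. They are the partial derivatives in the coordinates $(\log x,y)$. The word ``locally'' always refers to neighborhoods of all points of $V$, including those of the boundary, even for functions defined only on $V^\circ$. We write $g\asymp h$ if $g/h$ is locally bounded above and below by positive constants.

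\begin{defin}
Let $s\ge1$. We denote by $\G^s(V)$ the algebra of locally definable $C^s$ functions $g$ on $V^\circ$ such that $D^\alpha g$ extends continuously to $V$ for all $|\alpha|\le s$. A \emph{unit} is an element of $\G^s(V)$ which is positive on $V$. A \emph{monomial of class $s$} is a function on $V^\circ$ which is locally $x^\alpha u$, with $\alpha\in K^k$ and $u$ a unit. A \emph{morphism} is a continuous map which sends interior to interior, and pulls back boundary coordinates to monomials and free coordinates to elements of $\G^s$.
\end{defin}

A locally bounded monomial belongs to $\G^s$. If $\mu$ is a monomial, the $D^\alpha\log\mu$ with $1\le|\alpha|\le s$ extend continuously. Hence, by the chain rule in the coordinates $(\log x,y)$, morphisms pull back $\G^s$ to $\G^s$ and monomials to monomials.

\begin{lema}\label{lem:local}
The following hold near the origin of $\R_+^k\times\R^l$.
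\begin{enumerate}
\item[a)] If $g\in\G^s$ and $i\le k$, then $D_ig$ vanishes on $\{x_i=0\}$.
\item[b)] If $g\in\G^s$, then $g(|\xi_1|^N,\dots,|\xi_k|^N,y)$ is $C^s$ near $0\in\R^{k+l}$ for all large $N$.
\item[c)] Let $x_i'=x_i^{a_i}u_i$, with $a_i\in K_{>0}$ and $u_i$ units. Let $y'_1,\dots,y'_l\in\G^s$ satisfy $\det(\partial y'/\partial y)(0)\ne0$. Then $(x',y')$ is a local isomorphism.
\end{enumerate}
\end{lema}
\begin{proof}
If a) failed, $g$ would diverge like $\log x_i$. For b), off the coordinate hyperplanes the derivative $\partial_\xi^\alpha\partial_y^\beta$ of the composite function equals $\xi^{-\alpha}$ times a linear combination of terms $D^\gamma\partial_y^\beta g$, where $\gamma\le\alpha$ has the same support as $\alpha$. By a) and \L ojasiewicz's inequality, each term is $O(\prod_{\alpha_i>0}x_i^\varepsilon)$. If $N\varepsilon>s$, all derivatives of order at most $s$ therefore extend continuously across the hyperplanes, and b) follows.

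For c), we may assume that $a_i=1$. Put $x_i=|\xi_i|^N$. By b), the map $(\xi,y)\mapsto((\xi_iu_i^{1/N})_i,y')$ is $C^s$, and its Jacobian at $0$ is invertible. Its local inverse is definable and $C^s$, and multiplies each of the first $k$ coordinates by a positive $C^s$ function. Since definable $C^s$ functions belong to $\G^s$, this gives the inverse morphism.
\end{proof}

A \emph{generalized manifold of class $s$}, or simply a manifold, is a second countable Hausdorff space $M$ with an atlas whose transition maps are morphisms. Its interior $M^\circ$ is an ordinary $C^s$ manifold. The boundary coordinates of two charts centered at $p$ agree up to order, positive powers and units, because the two matrices of exponents are non-negative and mutually inverse. Let $e(p)$ be their number. The \emph{strata} are the connected components of the fibers of $e$. They are $C^s$ manifolds, on which $\G^s$ functions restrict to $C^s$ functions. On a compact manifold, ``locally definable'' is shortened to ``definable''.

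We always require a \emph{boundary system}. This is a finite family $x_1,\dots,x_k\in\G^s(M)$ of functions positive on $M^\circ$ such that, at each point, those which vanish are the boundary coordinates of a centered chart. We put $E_i=\{x_i=0\}$.

Each manifold comes with a compact subset, its \emph{core}, and may be replaced at any time by a neighborhood of it. The core of a compact manifold is the whole manifold, and the core of a blowing-up is the preimage of the core. Morphisms send cores into cores. Only finitely many components of $E_i$ meet the core. Discarding the others and splitting $x_i$ with cut-off functions, we may assume when convenient that each $E_i$ is connected. Every monomial is then globally of the form $x^\alpha u$.

The forms $dx_i/x_i$ and $dy_j$ are local frames of a continuous vector bundle on $M$, the \emph{logarithmic cotangent bundle}. Differentials are always regarded as sections of it, and $\vol_M$ denotes a local generator of its top exterior power. A morphism is a \emph{submersion} if it acts injectively on the fibers of these bundles. It is \emph{\'etale} if moreover the dimensions are equal. For $\sigma:M'\to M$ with $\dim M'=\dim M$, the function $\Jac\sigma=|\sigma^*\vol_M/\vol_{M'}|$ is well defined up to $\asymp$. By Lemma \ref{lem:local}, a function $w\in\G^s$ with $w(p)=0$ and $dw(p)\ne0$ can be taken as a free coordinate at $p$.

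\subsection{Blowing-ups}
\begin{defin}
A \emph{center} in $M$ is a closed subset $Y$ together with a tuple $z=(z_1,\dots,z_c)$ of $\G^s$ functions on a neighborhood $W$ of $Y$, such that $Y=\{z=0\}$ and $z$ is part of a centered chart at each point of $Y$. The \emph{blowing-up} $\sigma:M'\to M$ replaces $W$ by the closure in $W\times\mathbb S^{c-1}$ of the graph of $z/|z|$.
\end{defin}

Consider a point over $Y$ where $z_j/|z|\neq0$. A chart there consists of $|z_j|$, the quotients $z_i/|z_j|$ for $i\ne j$, and the remaining coordinates of a chart of $M$ containing $z$. These charts are compatible, $\sigma$ is a proper morphism, and it identifies $(M')^\circ$ with $M^\circ\setminus Y$. The choice of $z$ plays the role of the standardization in \cite{MRS,MPS}. We use three kinds of centers, where $a,b\in K_{>0}$:
\begin{itemize}
\item \emph{combinatorial}: $z=(x_i^a,x_j^b)$;
\item \emph{mixed}: $z=(x_i^a,w)$, with $w$ a free coordinate at the points of $Y$;
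\item \emph{transversal}: all the $z_j$ are free coordinates at the points of $Y$.
\end{itemize}
Let $\varrho$ be equal to $|z|$ near $\sigma^{-1}(Y)$ and a unit elsewhere. We obtain a boundary system on $M'$ by adding $\varrho$, and replacing $x_i$ by $x_i/\varrho^{1/a}$ whenever $x_i^a$ occurs in $z$.

Combinatorial and mixed blowing-ups are called \emph{elementary}. They do not change the interior, and we keep the same name for a function and its pull-back. In the above charts one reads off that
$$
\Jac\sigma\asymp1\ \text{ in the combinatorial case},\qquad \Jac\sigma\asymp\varrho\ \text{ in the mixed case}.
$$

\section{Principalization and Stratified Reduction}\label{sec:strat}

\subsection{Principalization of Pairs}
The first lemma and its proof come from \cite[Section 4]{MPS}, which builds on \cite[Lemma 4.10]{DS1}.

\begin{lema}\label{lem:order}
Let $\mu$ be a monomial on $M$. After finitely many combinatorial blowing-ups, near each point either $\mu$ or $1/\mu$ belongs to $\G^s$.
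\end{lema}
\begin{proof}
Write $\mu=x^\alpha u$ and count the pairs $(i,j)$ with $\alpha_i>0>\alpha_j$ and $E_i\cap E_j\ne\emptyset$. For such a pair, blow up with $z=(x_i^{\alpha_i},x_j^{-\alpha_j})$. This separates $E_i$ from $E_j$, and $\mu$ has exponent $0$ along the new component. So the number of pairs drops. When it is zero, the conclusion holds.
\end{proof}

The conclusion persists under further blowing-ups. Thus finitely many monomials can be made locally totally ordered by divisibility, and their sum is then a monomial.

\begin{lema}\label{lem:mixed}
Let $\mu\in\G^s(M)$ be a monomial, $W\subset M$ open and $w\in\G^s(W)$. Assume that $Y=\{p\in W:\mu(p)=w(p)=0\}$ is closed in $M$ and that $dw\ne0$ on $Y$. Put $\varrho=(\mu^2+w^2)^{1/2}$. There is a finite sequence $\sigma$ of mixed blowing-ups, with centers over $Y$, such that on $\sigma^{-1}(W)$ the function $\varrho$ is a monomial, $w/\varrho\in\G^s$, and $\Jac\sigma\asymp\varrho$.
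\end{lema}
\begin{proof}
Write $\mu=x^\alpha u$ and argue by induction on the number of nonzero exponents. If there are none, $\varrho$ is a unit. Otherwise, say $\alpha_1>0$, and blow up $Y\cap E_1$ with $z=(x_1^{\alpha_1},w)$. Over $W$, the function $\varrho_1=|z|$ is a monomial and $w_1=w/\varrho_1$ belongs to $\G^s$.

Put $\mu_1=\prod_{i\geq2}x_i^{\alpha_i}$. The common zeros of $\mu_1$ and $w_1$ form a closed set lying over $Y$, and $dw_1\ne0$ on this set. Indeed, over the center $w/x_1^{\alpha_1}$ is a free coordinate there, and off the center $\varrho_1$ is a unit. By induction, further blowing-ups make $\varrho_2=(\mu_1^2+w_1^2)^{1/2}$ a monomial, with $w_1/\varrho_2\in\G^s$. The total Jacobian is $\asymp\varrho_1\varrho_2$. Finally,
$$
\Big(\frac{\varrho}{\varrho_1\varrho_2}\Big)^2=u^2\Big(\frac{x_1^{\alpha_1}}{\varrho_1}\Big)^2\Big(\frac{\mu_1}{\varrho_2}\Big)^2+\Big(\frac{w_1}{\varrho_2}\Big)^2
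$$
is a unit, because $x_1^{\alpha_1}/\varrho_1=\mu_1/\varrho_2=1$ wherever $w_1/\varrho_2=0$.
\end{proof}

\begin{lema}[Pull-back]\label{lem:pull}
Let $\phi:P\to M$ be a submersion and $\sigma:M'\to M$ a finite sequence of elementary blowing-ups. There are a finite sequence of elementary blowing-ups $\sigma':P'\to P$ and a submersion $\phi':P'\to M'$ such that $\sigma\circ\phi'=\phi\circ\sigma'$.
\end{lema}
\begin{proof}
It suffices to treat one blowing-up, with tuple $z=(z_1,z_2)$ on $W$. If it is combinatorial, apply Lemma \ref{lem:order} to $(z_1/z_2)\circ\phi$. If it is mixed, apply Lemma \ref{lem:mixed} to $z\circ\phi$; the hypothesis on the differential holds because $\phi$ is a submersion. In both cases, on the part of $P'$ over $W$ the function $|z|$ is a monomial and $z/|z|$ has components in $\G^s$. The charts of $M'$ then show that $\phi\circ\sigma'$ lifts to a morphism $\phi'$. Moreover, $\Jac\sigma'\asymp(\Jac\sigma)\circ\phi'$.

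Near any point of $P$, we can choose a tuple $m$ of $d=\dim P-\dim M$ local coordinates, the free ones translated so as to be positive, such that $(\phi,m)$ is \'etale with values in $M\times\R_+^d$. Comparing Jacobians in the equality
$$
(\sigma\times\mathrm{id})\circ(\phi',m\circ\sigma')=(\phi,m)\circ\sigma'
$$
shows that $(\phi',m\circ\sigma')$ is \'etale. Hence $\phi'$ is a submersion.
\end{proof}

\subsection{Stratified Reduction of Moderate Functions}

\begin{lema}\label{lem:cont}
Let $u$ be a locally definable $C^1$ function on $M^\circ$ such that $u$ and its first logarithmic derivatives are locally bounded. After finitely many combinatorial blowing-ups, $u$ extends continuously to the boundary.
\end{lema}
\begin{proof}
The hypothesis is stable under blowing-ups. Let $k\geq1$ and assume that $u$ has a limit at every point with $e>k$, which is vacuous for $k=\dim M$. We obtain the same for $e\ge k$, and the lemma follows by descending induction.

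We may assume that $M$ is covered by finitely many coordinate boxes on which $u$ is definable, with boundary coordinates in the boundary system. For each box and each set $I$ of $k$ of its boundary coordinates, write the points as $(x_I,v)$. For $v$ with positive boundary coordinates and $c\in\R$, let $A_{v,c}$ be the boundary of $\{x_I:u(x_I,v)>c\}$ in the open box of the variables $x_I$. These sets have dimension less than $k$, so Lemma \ref{lem:walls} provides a finite set $\Lambda$ of exponents. Apply Lemma \ref{lem:order} to all the monomials $x_I^\lambda$, $\lambda\in\Lambda$, arising in this way. We get an \'etale morphism $\sigma:M'\to M$.

Let $q\in M'$ with $e(q)\ge k$ and put $p=\sigma(q)$. Let $B$ be the matrix of exponents of the boundary coordinates at $p$ in terms of the boundary coordinates $x'$ at $q$. By Lemma \ref{lem:local} a), the columns of the logarithmic Jacobian matrix at $q$ corresponding to $x'$ are the columns of $B$, completed by zeros. So $B$ has rank $e(q)$, and $e(p)\ge e(q)$. If $e(p)>k$, then $u$ has a limit at $p$, hence at $q$.

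Otherwise $e(p)=e(q)=k$ and $B$ is invertible. Write $p=(0,v)$ in one of the boxes. For $\lambda\in\Lambda$, the exponent $\lambda B$ of $x_I^\lambda$ at $q$ is nonzero and has no two entries of opposite signs. So $x_I^\lambda$ tends to $0$ or to $\infty$ at $q$. Therefore, for each $c$, there is a neighborhood $V$ of $q$ such that $V^\circ$ is connected and $x_I(V^\circ)$ avoids $A_{v,c}$. The function $u(x_I,v)$, with $v$ fixed, is then either $>c$ on all of $V^\circ$ or $\le c$ on all of $V^\circ$. Since this holds for every $c$, it has a limit at $q$. So does $u$, which is uniformly Lipschitz in the variables $v$ near $p$.
\end{proof}

\begin{prop}\label{prop:strat}
Let $M$ be of class $s+1$, with $s\ge2$. Let $f$ be a positive, locally definable $C^{s+1}$ function on $M^\circ$. Assume that $f$ is \emph{moderate}, meaning that $D^\alpha\log f$ is locally bounded for $1\le|\alpha|\le s+1$. Then $f$ becomes a monomial of class $s$ after finitely many combinatorial blowing-ups.
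\end{prop}
\begin{proof}
The functions $D^\alpha\log f$, $|\alpha|\geq 1$, are locally definable. Take a finite partition of unity near the core, subordinate to charts. Apply Lemma \ref{lem:cont} to the products of its members with the $D^\alpha\log f$, $1\le|\alpha|\le s$. By the chain rule, on the resulting manifold all logarithmic derivatives of $\log f$ of orders $1$ to $s$ extend continuously.

Work in a centered chart and put $b_j=D_j\log f\in\G^{s-1}$. If $x_i$ is a boundary coordinate, then $D_jb_i=D_ib_j$ vanishes on $\{x_i=0\}$ for all $j$. So $b_i$ is a constant $\lambda_i$ on this face, and $b_i-\lambda_i=O(x_i^\varepsilon)$ by \L ojasiewicz's inequality. The function $h=\log f-\sum\lambda_i\log x_i$ thus satisfies $\partial h/\partial x_i=O(x_i^{\varepsilon-1})$ and $\partial h/\partial y_j=O(1)$. Hence it extends continuously. Restricting $f=x^\lambda e^h$ to lines parallel to the axes shows that $\lambda_i\in K$. So $e^h$ is definable, and it is a unit.
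\end{proof}

\section{Reduction of Singularities on an Orthant}\label{sec:orthant}

Throughout this section $T=\R_{>0}^{n-1}$. A closed subset of $T\times\R$ or of $T\times\R_{>0}$ is called \emph{proper} if its projection to $T$ is a proper map.

\subsection{Global Differentiable Choice}

\begin{lema}\label{lem:choice}
Let $\Omega\subset T\times\R^m$ be an open definable set with nonempty fibers over $T$, and let $q\geq1$. There are finitely many definable $C^q$ maps $\gamma_l:T\to\R^m$ such that, for each $t\in T$, we have $(t,\gamma_l(t))\in\Omega$ for some $l$.
\end{lema}
\begin{proof}
We find maps that serve all $t$ in a given closed definable set $A\subset T$, by induction on $\dim A$. Take a definable section $\gamma$ of $\Omega$ over $A$. It is continuous off a closed subset $A'$ of smaller dimension. By induction, finitely many maps serve $A'$, and hence an open definable neighborhood $O$ of $A'$. If the closed set $A\setminus O$ is nonempty, extend $\gamma|_{A\setminus O}$ to a continuous definable map $\tilde\gamma$ on $T$. Then approximate $\tilde\gamma$ by a $C^q$ map, with an error smaller than
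$$
\min\big\{1,\dist((t,\tilde\gamma(t)),(T\times\R^m)\setminus\Omega)\big\}+\dist(t,A\setminus O).
$$
This map serves $A\setminus O$.
\end{proof}

The same holds with factors $\R_{>0}$ in place of $\R$, since the two are Nash diffeomorphic.

\subsection{Estimates along the Fibers}

\begin{lema}\label{lem:one}
Let $(f_t)$ be a definable family of positive $C^q$ functions on an open interval $I$. There are $C,N$ such that, for each $t$, some nonempty set $A_t\subset\R$ with at most $N$ points satisfies
$$
|(\log f_t)^{(k)}(y)|\,\dist(y,A_t)^k\le C\qquad(y\in I,\ 1\le k\le q).
$$
\end{lema}
\begin{proof}
Put $g_k=(\log f_t)^{(k)}$. First, $|J|\min_J|g_1|$ is bounded over all $t$ and all compact intervals $J\subset I$. Otherwise, choose definably for each $L>0$ a pair $(t,J)$ for which this number exceeds $L$. The larger of the values of $f_t$ at the ends of $J$, divided by the smaller, is then a definable function of $L$ exceeding $e^L$. This is impossible.

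Choose $A_t$, of bounded cardinality and containing the finite ends of $I$, so that every $g_k$ is monotone and of constant sign on each component of $I\setminus A_t$. Let $d=\dist(y,A_t)>0$. There is an interval $J$ of length $d/2$, with one end at $y$, on which $|g_k|\ge|g_k(y)|$. For $k=1$, this bounds $d|g_1(y)|$. For $k>1$, it gives $(d/2)|g_k(y)|\le2\max_J|g_{k-1}|$. The points of $J$ are at distance at least $d/2$ from $A_t$, so we conclude by induction on $k$.
\end{proof}

A \emph{disc} is a pair of definable $C^q$ functions $\theta_j:T\to\R$ and $\rho_j:T\to\R_{>0}$. We attach to it the positive function
$$
d_j(t,y)=\big((y-\theta_j(t))^2+\rho_j(t)^2\big)^{1/2}.
$$

\begin{lema}\label{lem:vert}
Let $f$ be a positive definable $C^q$ function on $T\times\R$, equal to $1$ outside a proper definable set $\Sigma$. There are finitely many discs and a constant $C$ such that
\begin{equation}\label{eq:vert}
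|\partial_y^k\log f|\,(\min_jd_j)^k<C\quad\text{on }T\times\R,\qquad1\le k\le q.
\end{equation}
\end{lema}
\begin{proof}
Let $C_0,N$ be given by Lemma \ref{lem:one} for the family $f(t,\cdot)$, and put $C=2^q(C_0+2)$. Let $\Omega$ be the set of $(t,\theta,\rho)\in T\times\R^N\times\R_{>0}^N$ for which \eqref{eq:vert} holds on the fiber over $t$. It is definable, and it is open because $\Sigma$ is proper.

The fibers of $\Omega$ are nonempty. Indeed, let the $\theta_j$ enumerate $A_t$, and take all $\rho_j$ equal to a number $\rho$ so small that $|\partial_y^k\log f|\le\rho^{-k}$ on the fiber. Then use $\min_jd_j\le2\max\{\dist(y,A_t),\rho\}$.

Now apply Lemma \ref{lem:choice} and take all the resulting discs together. Adding discs only decreases $\min_jd_j$.
\end{proof}

\subsection{Estimates across the Fibers}
The next lemma reduces the remaining derivatives to finitely many functions on the base. The idea of working along the points where a derivative is largest comes from the Yomdin--Gromov lemma \cite{Gr}. We apply it to whole jets, by means of a basis of maximal determinant. This makes the resulting functions independent of any later modification of the base.

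\begin{lema}\label{lem:hor}
Let $F(t,w)$ be a positive definable $C^{2s}$ function on $T\times\R_{>0}$. Let $\Sigma$ be a proper definable set on which
\begin{equation}\label{eq:hyp}
|(w\partial_w)^k\log F|<C\qquad(1\le k\le s).
\end{equation}
There is a finite family $\mathcal F$ of positive definable $C^s$ functions on $T$ with the following property. Let $P$ be a manifold of class $s$, and let $(t,w):P^\circ\to T\times\R_{>0}$ be a map such that $w$ and all $g\circ t$, $g\in\mathcal F$, are monomials. Then the logarithmic derivatives of $\log F(t,w)$ of orders $1$ to $s$, restricted to $(t,w)^{-1}(\Sigma)$, are locally bounded on $P$.
\end{lema}
\begin{proof}
\emph{Step 1: the family $\mathcal F$.} Write $\log F=G(\tau,v)$, where $\tau=\log t$ and $v=\log w$. Let $J(t,w)\in\R^m$ be the vector of the derivatives $\partial_\tau^\alpha\partial_v^kG$ with $|\alpha|\ge1$ and $|\alpha|+k\le s$. It is a continuous definable function of $(t,w)$. Let $\Sigma'\supset\Sigma$ be the open set where \eqref{eq:hyp} holds.

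Let $\Omega$ be the set of $(t,w_1,\dots,w_m)$ for which $\R^m$ has a basis $b_1,\dots,b_m$ such that:
\begin{itemize}
\item each $b_l$ is either a vector of the standard basis, or equals $J(t,w_l)$ with $(t,w_l)\in\Sigma'$;
\item for all $w\in\Sigma_t$, the coordinates of $J(t,w)$ in this basis have modulus $<2$.
\end{itemize}
The set $\Omega$ is definable, and it is open because $\Sigma$ is proper. To see that its fibers are nonempty, consider the compact set formed by $J(t,\Sigma_t)$ and the standard basis. Choose $m$ vectors in it whose determinant has maximal modulus, and apply Cramer's rule.

Lemma \ref{lem:choice} gives finitely many definable $C^s$ functions $w_l:T\to\R_{>0}$ among which, for each $t$, we find the entries of a point of $\Omega_t$. Let $\kappa(u)=u+\sqrt{1+u^2}$, a diffeomorphism from $\R$ onto $\R_{>0}$. We take for $\mathcal F$ the family of functions
$$
t_i,\qquad w_l(t),\qquad F(t,w_l(t)),\qquad \kappa\big(((w\partial_w)^k\log F)(t,w_l(t))\big)\quad(1\le k\le s).
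$$

\emph{Step 2: the estimate.} Work in a relatively compact part of a chart of $P$, with coordinates $\xi=(\log x,y)$ on the interior. Let $\xi_0$ be a point with image $(t_0,w_0)\in\Sigma$. Below, ``bounded'' refers to values at $\xi_0$ and to constants independent of $\xi_0$. Put
$$
v_l(\xi)=\log w_l(t(\xi)),\qquad g_{lk}(\xi)=(\partial_v^kG)(\tau(\xi),v_l(\xi)).
$$
The derivatives of orders $1$ to $s$ of $\tau$, $\log w$, $v_l$, $g_{l0}$ and $\log\kappa(g_{lk})$, $1\le k\le s$, are bounded, since these functions are logarithms of monomials. If $(t_0,w_l(t_0))\in\Sigma'$, then $|g_{lk}(\xi_0)|<C$ for $1\le k\le s$. In that case these $g_{lk}$ are bounded together with their derivatives up to order $s$.

Put $H(\xi,v)=G(\tau(\xi),v)$. By the chain rule, the vector of the derivatives $\partial_\xi^\alpha\partial_v^kH(\xi_0,v)$, with $|\alpha|\ge1$ and $|\alpha|+k\le s$, equals $AJ(t_0,e^v)$. Here $A$ is a bounded matrix which does not depend on $v$. For $l$ such that $(t_0,w_l(t_0))\in\Sigma'$, Taylor's formula in $v$ gives
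$$
\partial_v^kH(\xi,v_l(\xi_0))=\sum_{i=0}^{s-k}g_{l,k+i}(\xi)\,\frac{(v_l(\xi_0)-v_l(\xi))^i}{i!}+o(|\xi-\xi_0|^{s-k}).
$$
So the left-hand side and the sum have the same derivatives of orders $1$ to $s-k$ at $\xi_0$, and these are bounded. The value $g_{l0}(\xi_0)$ does not occur in them. This says that $AJ(t_0,w_l(t_0))$ is bounded.

Thus $A$ is bounded on each vector of the basis attached to $t_0$, and hence on $J(t_0,w_0)$. Together with \eqref{eq:hyp}, this bounds all derivatives of $H$ of orders $1$ to $s$ at $(\xi_0,\log w_0)$. We conclude by substituting $v=\log w(\xi)$.
\end{proof}

\subsection{Principalization of Discs}
Given discs $(\theta_j,\rho_j)$, $1\le j\le N$, put $\theta_0=\rho_0=0$ and $d_0=y$. For $0\le i<j\le N$, define on $T$ the function
$$
d_{ij}=\big((\theta_i-\theta_j)^2+\rho_i^2+\rho_j^2\big)^{1/2}.
$$

\begin{lema}\label{lem:discs}
Let $B\to\R_+^{n-1}$ be a sequence of elementary blowing-ups of class $s$ on which the functions
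\begin{equation}\label{eq:base}
\rho_j,\qquad d_{ij},\qquad2+(\theta_i-\theta_j)/d_{ij}\qquad(0\le i<j\le N)
\end{equation}
are monomials. Let $P\to B\times\R_+$ be \'etale, and call $y$ its last component. After finitely many elementary blowing-ups of $P$, each $d_j$ is a monomial and $(y-\theta_j)/d_j\in\G^s$.
\end{lema}
\begin{proof}
Note that $(\theta_i-\theta_j)/d_{ij}\in\G^s(B)$, since the last functions in \eqref{eq:base} are bounded monomials. On the current manifold $P$, put $\Delta=|\vol_B\wedge dy/\vol_P|$. We prove by induction on $l$ that the conclusion can be reached for all $j\le l$, together with
$$
\Delta\asymp\min_{j\le l}d_j.
$$
This holds for $l=0$, because the map is \'etale.

Assume it for $l-1$. By Lemma \ref{lem:order}, after combinatorial blowing-ups the functions $d_j+d_{jl}$, $j<l$, are monomials and are locally ordered by divisibility. This does not change $\Delta$ up to $\asymp$. Then
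$$
m=\Big(\sum_{j<l}(d_j+d_{jl})^{-1}\Big)^{-1}
$$
is a monomial. The triangle inequalities $d_{jl}\le d_j+d_l$ and $d_l\le d_j+d_{jl}$ give
$$
m\asymp\min_{j<l}(d_j+d_l)\asymp\max\{\Delta,d_l\}.
$$
Put $\mu=\rho_l/m$ and $w=(y-\theta_l)/m$, so that $(\mu^2+w^2)^{1/2}=d_l/m$. The monomial $\mu$ is locally bounded, so $\mu\in\G^s$. Near any point, $m\asymp d_j+d_{jl}$ for some $j<l$, and then
$$
w=\frac{d_j}{m}\cdot\frac{y-\theta_j}{d_j}+\frac{d_{jl}}{m}\cdot\frac{\theta_j-\theta_l}{d_{jl}}\in\G^s.
$$
At a common zero of $\mu$ and $w$, the quotient $d_l/m$ tends to $0$. Hence $\Delta\asymp m$ nearby, and the form
$$
\vol_B\wedge dw=m^{-1}\vol_B\wedge dy-w\,\vol_B\wedge d\log m
$$
does not vanish at that point. So Lemma \ref{lem:mixed} applies. It makes $d_l/m$ a monomial and puts $(y-\theta_l)/d_l$ in $\G^s$. It replaces $\Delta$ by $\Delta d_l/m\asymp\min\{\Delta,d_l\}$, as required.
\end{proof}

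\subsection{The Induction on the Dimension}

\begin{teo}\label{th:orthant}
Let $1\le r\le s$, let $L\subset\R_+^n$ be compact, and let $f_1,\dots,f_m$ be positive definable $C^r$ functions on $\R_{>0}^n$. There is a finite sequence of elementary blowing-ups of class $s$, over a neighborhood of $L$, after which the $f_i$ are monomials of class $r$.
\end{teo}
\begin{proof}
We argue by induction on $n$, for all $r$ and $s$. We may assume $s\ge2$. Put $q=2s+2$. By approximation, there are positive definable $C^q$ functions $g_i$ with $|D^\alpha(g_i/f_i-1)|<x_1\cdots x_n$ for $|\alpha|\le r$. Then $g_i/f_i$ is a unit of class $r$ on $\R_+^n$. So we may assume that the $f_i$ are $C^q$. By Proposition \ref{prop:strat}, it suffices to make them moderate by elementary blowing-ups of class $s+1$. For $n=1$ they are already moderate, by Lemma \ref{lem:one}.

\smallskip

\emph{Step 1: the projection.} For $n\geq2$, consider
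$$
t=(x_1,\dots,x_{n-2},x_{n-1}x_n),\qquad y=x_n.
$$
The morphism $(t,y):\R_+^n\to\R_+^{n-1}\times\R_+$ is \'etale and identifies $\R_{>0}^n$ with $T\times\R_{>0}$. Choose $c$ with $L\subset[0,c)^n$. On $(0,c]^n$ we have $t_{n-1}/c\le y\le c$. Replace $f_i$ by $\chi f_i+1-\chi$, where $\chi$ is a cut-off function equal to $1$ on this region. In this way we may assume that the $f_i$ are defined on $T\times\R$ and equal to $1$ outside the proper set
$$
\Sigma=\{t_{n-1}/(2c)\le y\le2c\}.
$$
Merging the $\Sigma$-cut-off into $t$ is the reason for multiplying the last two coordinates: over each point of $T$, only a compact range of $y>0$ matters.

\smallskip

\emph{Step 2: the functions on the base.} By Lemma \ref{lem:vert}, choose discs $(\theta_j,\rho_j)$, $1\le j\le N$, such that \eqref{eq:vert} holds for every $f_i$. The proper sets $\Sigma_j=\Sigma\cap\{d_j=\min_{1\le l\le N}d_l\}$ cover $\Sigma$. Put
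$$
\omega_j=\frac{d_j+(y-\theta_j)}{\rho_j}=\frac{\rho_j}{d_j-(y-\theta_j)}.
$$
Then $(t,\omega_j):T\times\R\to T\times\R_{>0}$ is a definable $C^q$ diffeomorphism, and $y=\theta_j+\rho_j\sinh(\log\omega_j)$. The derivatives of $y$ with respect to $\log\omega_j$ are alternately $d_j$ and $y-\theta_j$, so they have modulus at most $d_j$. By \eqref{eq:vert} and the chain rule, $(\omega_j\partial_{\omega_j})^k\log f_i$ is bounded on $\Sigma_j$ for $1\le k\le s+1$.

Apply Lemma \ref{lem:hor}, with $s+1$ in place of $s$, to each $f_i$ on each $\Sigma_j$, in the coordinates $(t,\omega_j)$. Let $\mathcal F$ be the union of the resulting families and of the functions \eqref{eq:base}. It is a finite family of positive definable $C^{s+1}$ functions on $T$.

\smallskip

\emph{Step 3: the blowing-ups.} By induction, there is a sequence of elementary blowing-ups $B\to\R_+^{n-1}$ of class $s+1$, over a neighborhood of $t(L)$, on which the members of $\mathcal F$ are monomials of class $s+1$. Take its product with $\R_+$ and pull it back by $(t,y)$, using Lemma \ref{lem:pull}. We get a sequence of elementary blowing-ups $P\to\R_+^n$ over a neighborhood of $L$, and an \'etale morphism $P\to B\times\R_+$.

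Blow up $P$ further as in Lemma \ref{lem:discs}. Near each point, one of $1\pm(y-\theta_j)/d_j$ is a unit. Hence one of the two expressions for $\omega_j$ shows that $\omega_j$ is a monomial. By Lemma \ref{lem:hor}, the logarithmic derivatives of $\log f_i$ of orders $1$ to $s+1$ are locally bounded over each $\Sigma_j$. They vanish outside $\Sigma$. So the $f_i$ are moderate.
\end{proof}

\section{Global Reduction of Singularities}\label{sec:global}

\subsection{Functions on Compact Manifolds}

\begin{lema}\label{lem:embed}
Let $M$ be compact of class $s+2$. After replacing its boundary system by suitable powers, there are units $h_1,\dots,h_l$ such that $\iota=(x,h):M\to\R_+^N$, $N=k+l$, is injective and, near each point, some of its components form a chart. Moreover, there are a neighborhood $W$ of $\iota(M)$ and a morphism $\pr:W\to M$ of class $s$ such that $\pr\circ\iota=\mathrm{id}$ and each $x_i\circ\pr$ is the $i$-th coordinate times a unit.
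\end{lema}
\begin{proof}
Take finitely many charts with boundary coordinates in the boundary system, and cut-off functions supported in them which equal $1$ on open sets covering $M$. For the $h_j$, take these cut-off functions and their products with the free coordinates, plus large constants.

Replace each $x_i$ by a root of high order. By Lemma \ref{lem:local} b), the set
$$
\widetilde M=\{(\xi,h):(|\xi_1|,\dots,|\xi_k|,h)\in\iota(M)\}
$$
is then locally a $C^{s+2}$ graph. So it is a compact definable $C^{s+2}$ submanifold of $\R^N$. The nearest point retraction onto $\widetilde M$ is definable and $C^{s+1}$, and it commutes with the reflections $\xi_i\mapsto-\xi_i$. Its $i$-th component, for $i\le k$, is therefore $\xi_iu_i$ with $u_i$ of class $C^s$. By density, $u_i=1$ on $\widetilde M$. The restriction of the retraction to $\R_+^N$, near $\iota(M)$, gives $\pr$.
\end{proof}

\begin{prop}\label{prop:func}
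Let $M$ be compact of class $s+2$, and let $1\le r\le s$. Finitely many positive definable $C^r$ functions $f_i$ on $M^\circ$ become monomials of class $r$ after a finite sequence of elementary blowing-ups of class $s$.
\end{prop}
\begin{proof}
Using a cut-off function, choose positive definable $C^r$ functions $F_i$ on $\R_{>0}^N$ which agree with $f_i\circ\pr$ near $\iota(M)$. Let $A$ be a small ball around $\mathbf 1=(1,\dots,1)$ in $\R_{>0}^N$. For $p\in M$ and $a\in A$, put
$$
\phi(p,a)=(a_1\iota_1(p),\dots,a_N\iota_N(p)),\qquad \psi_a(p)=\pr(\phi(p,a)).
$$
By Lemma \ref{lem:local} c), the map $(p,a)\mapsto(\psi_a(p),a)$ is a local isomorphism along the compact set $M\times\{\mathbf 1\}$, where it is the identity. So every $\psi_a$ is an automorphism of $M$ of class $s$, if $A$ is small enough.

The morphism $\phi$ is a submersion, as one sees by differentiating in $a$. Apply Theorem \ref{th:orthant} to the $F_i$ over the closure of $\phi(M\times A)$, and then Lemma \ref{lem:pull}. We get a sequence of elementary blowing-ups of $M\times A$ on which the functions $f_i(\psi_a(p))$ are monomials of class $r$.

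By Sard's theorem, there is $a^0\in A$ which is a regular value of the projection to $A$, restricted to each stratum of each center. At the points of a center lying over $a^0$, the tuple $z$ and the functions $a_j-a_j^0$ are then together part of a chart, by Lemma \ref{lem:local} c). The charts of a blowing-up now show, step by step, that the fibers over $a^0$ form a sequence of elementary blowing-ups $\sigma:M'\to M$. The functions $f_i\circ\psi_{a^0}\circ\sigma$ are monomials. Transporting the centers by the automorphism $\psi_{a^0}$, we see that $\psi_{a^0}\circ\sigma$ is the required sequence.
\end{proof}

\subsection{Submanifolds}

\begin{prop}\label{prop:sub}
Let $M$ be compact of class $s+2$, and let $S$ be a closed definable $C^{s+2}$ submanifold of $M^\circ$. There is a finite sequence of elementary blowing-ups of class $s$ after which the closure of $S$ is locally defined by the vanishing of some free coordinates. If the normal bundle of $S$ has a definable $C^s$ frame, this closure is a transversal center.
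\end{prop}
\begin{proof}
We move $S$ by a very small generic isotopy, at a scale which Proposition \ref{prop:func} makes visible on the boundary. Identify $M$ with $\iota(M)\subset\R^N$. Put $U=M^\circ$ and $\delta=x_1\cdots x_k$; after rescaling, $\delta\le1$.

\smallskip

\emph{Step 1: a tube.} For $q\in S$, let $\Pi_q$ be the orthogonal projection of $\R^N$ onto the normal space of $S$ in $T_qU$. For small $v$ in the image of $\Pi_q$, let $\Theta(q,v)$ be the point of $U$ nearest to $q+v$. This map is definable and $C^{s+1}$.

There is a radius $\eta(q)=c\,\delta(q)^{\ell_0}$ such that $\Theta$ embeds $\{|v|\le\eta(q)\}$ in $U$, with
$$
\delta(q)/2\le\delta(\Theta(q,v))\le2\delta(q).
$$
Indeed, over each compact set $S\cap\{\delta\ge b\}$ a constant radius works. The supremum of these radii is a positive definable function of $b$, hence at least a multiple of a power of $b$. The displayed inequality then gives global injectivity. The tube is closed in $U$, and we regard $q$ and $v$ as functions on it.

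\smallskip

\emph{Step 2: the isotopy.} Let $\chi:\R^N\to[0,1]$ be a definable $C^{s+1}$ function, equal to $1$ for $|v|\le1/2$ and to $0$ for $|v|\ge3/4$. Put $\varepsilon=\eta(q)\delta(q)^\ell$, with $\ell$ large. For $a$ in a small ball $A$ around $0\in\R^N$, of radius less than $1/4$, define
$$
\psi_a(\Theta(q,v))=\Theta\big(q,\;v+\varepsilon\,\chi(v/\eta(q))\,\Pi_qa\big),
$$
and let $\psi_a$ be the identity outside the tube. On each fiber it is a compactly supported perturbation of the identity by a contraction. So it is a diffeomorphism of $U$.

On the tube we have $\psi_a(p)-p=E(p,\delta(q)^\ell a)$. Here $E$ is a definable $C^{s+1}$ map on $U\times\overline A$ which does not depend on $\ell$, and $E(p,0)=0$. By \L ojasiewicz's inequality, the derivatives of $E$ of order at most $s+1$, and those of $\delta(q)$, are bounded by a fixed power of $1/\delta$. Hence the logarithmic derivatives of $\psi_a(p)-p$ of order at most $s$ are $O(\delta^{\ell-\ell_1})$, with $\ell_1$ independent of $\ell$. Fix $\ell>\ell_1+1$. Then the components of $(\psi_a(p)-p)/\delta$ belong to $\G^s(M)$ and vanish on $\partial M$. By Lemma \ref{lem:local} c), $\psi_a$ extends to an automorphism of $M$ of class $s$.

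\smallskip

\emph{Step 3: transversality.} Consider the bounded definable $C^s$ maps
$$
\beta=\chi(v/\varepsilon),\qquad V=\beta\,v/\varepsilon,\qquad Q=\beta\,\Pi_q,
$$
extended by zero to $U$. Add constants to their components and apply Proposition \ref{prop:func}. We get $\sigma:M'\to M$ on which these components belong to $\G^s$.

Let $O=\{|V|<\beta/2\}$, an open subset of $M'$. On $O\cap U$ we have $\beta=1$, $V=v/\varepsilon$ and $Q=\Pi_q$. By density, on all of $O$ the matrix $Q$ is an orthogonal projection and $QV=V$. The set
$$
Y_a=\{\beta=1,\ V=Qa\}
$$
is closed in $M'$, is contained in $O$, and satisfies $Y_a\cap U=\psi_a(S)$.

The section $V-Qa$ of the bundle $\operatorname{im}Q$ over $O\times A$ is a submersion in the variable $a$. By Sard's theorem, for almost every $a$ its restriction to each stratum of $O$ is transversal to zero. Fix such an $a$. By Lemma \ref{lem:local} c), the components of $V-Qa$ in a local frame are free coordinates at each point of $Y_a$. In particular, $Y_a$ is the closure of $\psi_a(S)$. So $\psi_a^{-1}\circ\sigma$ is the required sequence.

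Finally, suppose the normal bundle has a definable $C^s$ frame $e_1,\dots,e_c$, which we may take orthonormal. Add the maps $\beta\,e_j(q)$ to the list above. Then the functions $z_j=\langle V-a,\beta\,e_j(q)\rangle$ on $O$ make $Y_a$ a transversal center.
\end{proof}

\subsection{Proofs of the Main Statements}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $n=\dim M$ and $s_0=r+2n+4$. There is a filtration
$$
\emptyset=Z_{-1}\subset Z_0\subset\dots\subset Z_{n-1}=Z\cap M^\circ
$$
by definable sets closed in $M^\circ$, such that $S_d=Z_d\setminus Z_{d-1}$ is either empty or a $C^{s_0}$ submanifold of dimension $d$ with a definable normal frame of class $C^{s_0-1}$. To build it, go down from $d=n-1$. Choose definably a normal frame on the regular $d$-dimensional part of $Z_d$. Then put in $Z_{d-1}$ the closure of the remaining points of $Z_d$ and of the points where the frame is not differentiable enough.

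Suppose that, for some $0\le d\le n-1$, blowing-ups with centers over $Z$ have produced a compact manifold of class $s_0-2d$. Suppose also that its interior is identified with $M^\circ\setminus Z_{d-1}$ and that its boundary lies over $Z$. This holds for $d=0$. The set $S_d$ is a closed submanifold of this interior. By Proposition \ref{prop:sub}, elementary blowing-ups of class $s_0-2d-2$ turn its closure into a transversal center, which lies over $Z$. Blowing it up gives the same situation for $d+1$.

After $n$ steps we have a compact manifold of class $r+4$, whose interior is $M\setminus Z$ and whose boundary is the preimage of $Z$. This is a), and it is preserved by elementary blowing-ups. Proposition \ref{prop:func}, with $s=r+2$, now gives b). Proposition \ref{prop:sub}, with $s=r$ and $S=X$, gives c). This last step preserves b), since morphisms pull back monomials to monomials.
\end{proof}

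\begin{proof}[Proof of Theorem \ref{th:comp}]
Let $M$ be the sphere $\R^N\cup\{\infty\}$, and let $Z=\overline U\setminus U$, the closure being taken in $M$. Then $Z$ is closed and nowhere dense, and $U$ is closed in $M\setminus Z$. Extend the $f_i$ to positive definable $C^r$ functions on $M\setminus Z$, by means of a tubular neighborhood and a cut-off function. Apply Theorem \ref{th:main} with $X=U$, and let $U'$ be the closure of $\pi^{-1}(U)$.

By c), $U'$ is a compact generalized manifold of class $r$ with interior $U$. The $f_i$ are monomials on it, and $\pi:U'\to M$ is a morphism with image $\overline U$. Cover $U'$ by finitely many relatively compact charts with boundary coordinates in the boundary system. Replace every $x_i$ by $x_i^{1/\ell}$, with $\ell$ a large integer. By Lemma \ref{lem:local} b) and compactness, the transition maps, the units in the expressions of the $f_i$, and the map $\pi$ all become $C^r$ in the ordinary sense.
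\end{proof}

\end{document}
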